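\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathfrak C}}
\newcommand{\sym}{\textup{sym}}

\begin{document}

\title[The edge of the critical strip and Ramanujan in mean square]{Bounds at the edge of the critical strip and the Ramanujan conjecture in mean square}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the size of $L(1)$ when nothing is assumed about the size of the coefficients of $L(s)$. For a non-principal Dirichlet character $\chi$ modulo $q$, Littlewood \cite{Lit} deduced from the Riemann Hypothesis (RH) for $L(s,\chi)$ that
$$\frac{1}{\log\log q}\ll |L(1,\chi)|\ll \log\log q .$$
His proof has two steps. First RH shortens the Euler product, and then the bound $|\chi(p)|\le 1$ controls what remains. For an $L$-function $L(s)=\sum a_nn^{-s}$ of degree $d$, the second step calls for the Ramanujan bound $|a_p|\le d$.

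Following Iwaniec \cite{Iw}, Molteni \cite{Mol} and Brumley \cite{Br}, Xiannan Li \cite{Li} proved without either hypothesis that
\begin{equation}\label{li}
L(1)\ll \exp\Big(c\frac{\log \R}{\log\log \R}\Big),\qquad L(1,\pi)\ll \exp\big(c\sqrt{\log \R}\big).
\end{equation}
Here $\R$ is the conductor, $L(s)$ is any $L$-function converging absolutely for $\Re s>1$, and $\pi$ is automorphic. These are still the best published general bounds that we know. For recent unconditional work on lower bounds and on coefficients at prime powers, see Thorner \cite{Th} and Jiang \cite{Ji}.

Li also considered what RH gives without Ramanujan. From a bound $a_p\ll p^{\delta}$ he obtained $\log|L(1)|\ll(\log \R)^{2\delta}/\log\log \R$. With the known values of $\delta$ this is no better than his unconditional results, and he concluded that RH does not seem to help directly.

We show that it does help, because RH supplies a substitute for the second step as well as the first. Our main result, Theorem \ref{mean}, is that \emph{RH for a single $L$-function implies the Ramanujan bound in mean square, with the sharp constant}:
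\begin{equation}\label{headline}
\prod_{p\le x}\Big(1+\frac{|a_p|^2}{d^2p}\Big)\ll_L \log x .
\end{equation}
This is exactly what $|a_p|\le d$ and Mertens' theorem would give, and it is attained by $\zeta(s)^d$. No Rankin--Selberg convolution and no twist of $L(s)$ is needed.

With $x^\epsilon$ in place of $\log x$, mean square bounds follow from RH by Carlson's theorem \cite[\S 9.5]{Ti}; see also Conrey and Ghosh \cite{CG}. Such bounds allow all the mass of $|a_p|$ to sit on a set of primes of density zero. The bound \eqref{headline} excludes this.

At the edge of the strip, we prove that if the non-trivial zeros lie in $\Re s\le\Theta<1$, then
\begin{equation}\label{edge}
\log|L(1)|\ll \frac{(\log \R)^{\Theta}}{\log\log \R},
\end{equation}
and that if $L(s,\pi)$ and $L(s,\pi\times\tilde\pi)$ satisfy RH, then
\begin{equation}\label{quarter}
\log|L(1,\pi)|\ll \frac{(\log \R)^{1/4}}{\log\log \R}.
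\end{equation}
These are two-sided bounds. Thus RH halves both powers of $\log\R$ in \eqref{li}, and any zero-free half-plane lowers the first. Such half-planes have recently been obtained for Hecke $L$-functions of finite order \cite{OAI}, \cite{Liu}.

We should say plainly where we fall short. We do not lower the exponents in \eqref{li} unconditionally. Apart from Corollary \ref{squares} and Theorem \ref{main}(a), our theorems assume a hypothesis on zeros. Under RH we recover the full strength of Littlewood's bound in the $t$-aspect, but not in the conductor aspect.

Throughout, $\pi$ and $\pi'$ denote cuspidal automorphic representations of general linear groups over $\mathbb Q$, with central characters of finite order. We write $\lambda_\pi(p)$ for the $p$-th coefficient of $L(s,\pi)$.

\subsection{Application to coefficients of Maass forms}
Let $f$ be a Hecke--Maass cusp form for $SL_2(\mathbb Z)$ with Laplace eigenvalue $\lambda$ and Petersson norm $1$. If its first Fourier coefficient $\rho(1)$ is normalized as in \cite[\S1.1]{Li}, then $|\rho(1)|^{-2}$ is a constant multiple of $L(1,\sym^2f)$. Li bounds this by $\exp((\log\lambda)^{1/4+o(1)})$.

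\begin{cor}\label{maass}
Assume RH for $L(s,\sym^2f)$ and $L(s,\sym^4f\times\sym^4f)$. Then, for an absolute constant $c$,
$$|\rho(1)|^{-2}\asymp L(1,\sym^2f)\le \exp\Big(c\,\frac{(\log\lambda)^{1/8}}{\log\log\lambda}\Big).$$
\end{cor}

\subsection{Multiplicity one and sign changes}
Ramakrishnan \cite{Ra} conjectured that distinct cuspidal representations of $GL(n)$ differ on a set of primes of density at least $1/(2n^2)$. This follows from the Ramanujan conjecture. Rankin--Selberg theory alone does not even give a positive density, because the second moment of $\lambda_\pi(p)$ could be carried by a sparse set of primes. Applying \eqref{headline} to $L(s,\pi\times\tilde\pi)$ bounds the \emph{fourth} moment, and this removes the obstacle.

\begin{cor}\label{smo}
Let $\pi$ and $\pi'$ be on $GL(n)$ with $n\ge2$. Assume RH for $L(s,\pi\times\tilde\pi)$, and in part (a) also for $L(s,\pi'\times\tilde\pi')$.
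\begin{itemize}
\item[(a)] If $\pi\not\cong\pi'$, the primes with $\lambda_\pi(p)\ne\lambda_{\pi'}(p)$ have lower Dirichlet density at least $1/(4n^4)$.
\item[(b)] If $\pi$ is self-dual, the primes with $\lambda_\pi(p)>0$ have lower Dirichlet density at least $1/(4n^4)$, and so do those with $\lambda_\pi(p)<0$.
\end{itemize}
\end{cor}

As far as we know, for general $n$ a positive density had previously been obtained only by assuming a form of the Ramanujan conjecture or of functoriality.

\subsection{Symmetric and exterior squares}
For general $n$, the symmetric and exterior square $L$-functions on $GL(n)$ are not known to converge absolutely for $\Re s>1$, so they lie outside the class treated in \cite{Li}. We need convergence only in some right half-plane, and so we obtain the following unconditional result.

\begin{cor}\label{squares}
Let $\pi$ be on $GL(n)$, $n\ge 2$, with conductor $\R$, and let $r$ be $\sym^2$ or $\wedge^2$. The value of $L(s,\pi,r)$ at $s=1$, or its residue if there is a pole, is at most $\exp(c\log \R/\log\log \R)$ in absolute value. The constant $c$ depends only on $n$.
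\end{cor}

\subsection{Overview of paper}
The definitions and the two general theorems are in \S\ref{defs}. In \S\ref{meansec} we prove the mean square bound, and in \S\ref{edgesec} the bounds on the line $\Re s=1$. Rankin--Selberg $L$-functions enter in \S\ref{rssec}, where we prove \eqref{quarter} and the corollaries. In \S\ref{remsec} we comment on sharpness.

We use Weil's positivity criterion \cite{We}, tested against the square of a Dirichlet polynomial. Test functions of this kind go back to Montgomery and Odlyzko \cite{MO}, and underlie Soundararajan's resonance method \cite{So}. They are normally used to learn about zeros or values from known coefficients. We use them in the opposite direction. The main point is to take the polynomial to be a section of $L(s)^{1/d}$. The positivity then becomes a differential inequality for the mean square of the coefficients.

\subsection{Formal definitions}\label{defs}
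An \emph{$L$-function of degree $d$} is a function with the following properties.
\begin{itemize}
\item {\bf Euler product.} In some right half-plane,
$$L(s)=\prod_p\prod_{j=1}^d(1-\alpha_j(p)p^{-s})^{-1}=\sum_{n\ge1}\frac{a_n}{n^s},$$
where $|\alpha_j(p)|\le p^A$ for some $A$. None of our constants depends on $A$.
\item {\bf Analytic continuation.} There are $Q>0$, an integer $0\le m\le d$, and numbers $\mu_j$ with $\Re\mu_j\ge-1+\frac1{3d}$, such that
$$\Xi(s)=s^m(1-s)^mQ^{s/2}\prod_{j=1}^d\Gamma\Big(\frac{s+\mu_j}{2}\Big)L(s)$$
extends to an entire function of order at most $1$.
\item {\bf Functional equation.} $\Xi(s)=\omega\,\overline{\Xi(1-\bar s)}$ for some $|\omega|=1$.
\end{itemize}
We put
$$\R=(1+Q)\prod_{j=1}^d(3+|\mu_j|),\qquad L^*(1)=\lim_{s\to1}(s-1)^mL(s),$$
so that $\log \R>d$. We define $\Lambda_L(k)$ and $b_n$ by
$$-\frac{L'}{L}(s)=\sum_k\frac{\Lambda_L(k)}{k^s},\qquad L(s)^{1/d}=\prod_p\prod_j(1-\alpha_j(p)p^{-s})^{-1/d}=\sum_n\frac{b_n}{n^s}.$$
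The function $b_n$ is multiplicative and $b_p=a_p/d$. The Ramanujan conjecture $|\alpha_j(p)|\le 1$ would give $|b_n|\le1$.

Given $\frac12\le\Theta\le1$, we say that $L$ has \emph{abscissa $\Theta$} if $\Xi$ has no zeros in $\Re s>\Theta$. Thus RH means abscissa $\frac12$. An $L$-function whose Euler product converges absolutely for $\Re s>1$ has abscissa $1$.

\begin{thm}\label{mean}
There is an absolute constant $c_1$ with the following property. Let $L(s)$ have degree $d$ and satisfy RH, and put $x_0=\R^{c_1/d}$. Then for $x\ge x_0$,
\begin{equation}\label{bn}
\sum_{n\le x}\frac{|b_n|^2}{n}\ll\frac{\log x}{\log x_0}\sum_{n\le x_0}\frac{|b_n|^2}{n}
\end{equation}
and
\begin{equation}\label{ap}
\prod_{x_0<p\le x}\Big(1+\frac{|a_p|^2}{d^2p}\Big)\ll\frac{\log x}{\log x_0}.
\end{equation}
The implied constants are absolute.
\end{thm}

\begin{thm}\label{main}
Let $L(s)$ have degree $d$.
\begin{itemize}
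\item[(a)] If $L$ has abscissa $1$, then $|L^*(1)|\le\exp(c\log \R/\log\log \R)$, where $c$ depends only on $d$.
\item[(b)] If $L$ has abscissa $\Theta<1$, then $\log|L^*(1)|\ll_{d,\Theta}(\log \R)^\Theta/\log\log \R$.
\item[(c)] If $L$ satisfies RH, then for $|t|\ge100$,
$$(\log\log|t|)^{-d}\ll_L|L(1+it)|\ll_L(\log\log|t|)^d .$$
\end{itemize}
\end{thm}

Part (a) is Li's theorem under a weaker hypothesis. Once Lemma \ref{one} below is known, its proof is essentially his.

\section{Proof of Theorem \ref{mean}}\label{meansec}

\subsection{A bound for a quadratic form}
Let $L$ have abscissa $\Theta$. By the functional equation, the zeros $\rho$ of $\Xi$ lie in $0\le\Re s\le1$ and are symmetric under $s\mapsto1-\bar s$. The Hadamard product gives
\begin{equation}\label{had}
\Re\frac{\Xi'}{\Xi}(s)=\sum_\rho\Re\frac1{s-\rho}.
\end{equation}
Indeed, the two sides differ by a constant, and both change sign under $s\mapsto1-\bar s$. In particular $\Re\,\Xi'/\Xi\ge0$ for $\Re s>\Theta$. The Hadamard product also shows that $\Xi'/\Xi$ has polynomial growth in every closed vertical strip inside $\Re s>\Theta$.

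\begin{lemma}\label{form}
There is an absolute constant $c_0$ such that the following holds with
$$M(N)=d\log(N\log N)+c_0\log \R .$$
If $L$ has abscissa $\Theta$, then for all real $N\ge3$ and all complex numbers $r_n$,
$$2\Re\sum_{kh\le N}\frac{\Lambda_L(k)}{k^\Theta}\,r_h\overline{r_{kh}}\le M(N)\sum_{n\le N}|r_n|^2 .$$
\end{lemma}

\begin{proof}
We may assume that $\sum_{n\le N}|r_n|^2=1$. Fix a smooth real function $\phi$ supported in $[0,1]$ with $\int\phi^2=1$, and let $\psi(y)=\int\phi(y+v)\phi(v)\,dv$. Then $\psi$ vanishes for $|y|\ge1$, $|\psi|\le1$, and $\psi(y)=1+O(|y|)$. Put $T=4N\log N$ and
$$\varphi(u)=\sqrt T\sum_{n\le N}\overline{r_n}\,\phi\big(T(u-\log n)\big).$$
Its autocorrelation is
$$g(u)=\int \varphi(u+v)\overline{\varphi(v)}\,dv=\sum_{h,n\le N}r_h\overline{r_n}\,\psi\Big(T\Big(u-\log\frac nh\Big)\Big).$$
If $kh\ne n\le N$, then $|\log(kh/n)|\ge1/(2N)\ge2/T$. Hence
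\begin{equation}\label{g}
g(\log k)=\sum_{h\le N/k}r_h\overline{r_{kh}}\quad(k\ge1),\qquad g(u)=\psi(Tu)\quad(|u|\le1/T).
\end{equation}
For $u>1/T$ only the terms with $h<n$ contribute to $g(u)$. Such a term is supported in an interval of length $2/T$, on which $u\gg(n-h)/N$ and $e^{u/2}\ll\sqrt{n/h}$. By Cauchy--Schwarz,
\begin{equation}\label{off}
\int_{1/T}^\infty\frac{|g(u)|e^{u/2}}{1-e^{-2u}}\,du\ll\frac1T\sum_{h<n\le N}|r_hr_n|\Big(\sqrt{\frac nh}+\frac N{n-h}\Big)\ll\frac{N\log N}{T}\ll1 .
\end{equation}

The function $G(z)=\int g(u)e^{zu}\,du$ is entire and decays rapidly in vertical strips, and $G(it)=|\int\varphi(u)e^{itu}du|^2\ge0$. So for $\sigma>\Theta$,
$$\Re\,\frac1{2\pi i}\int_{(0)}\frac{\Xi'}{\Xi}(\sigma+z)G(z)\,dz\ge0 .$$
Move the contour far to the right. There we have
$$\frac{\Xi'}{\Xi}(s)=\frac{\log Q-d\gamma_0}{2}+\frac ms+\frac m{s-1}+\sum_{j=1}^d\int_0^\infty\frac{e^{-2u}-e^{-(s+\mu_j)u}}{1-e^{-2u}}\,du-\sum_k\frac{\Lambda_L(k)}{k^s},$$
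where $\gamma_0$ is Euler's constant. Integrate term by term, using $\frac1{2\pi i}\int G(z)e^{-zu}dz=g(u)$. Since $g$ has compact support, we may then let $\sigma\to\Theta$. This gives
\begin{equation}\label{weil}
\Re\sum_k\frac{\Lambda_L(k)}{k^\Theta}g(\log k)\le\frac{\log Q}2+2m\int_0^\infty|g(u)|e^{u/2}du+\sum_{j=1}^d\Re J(\Theta+\mu_j),
\end{equation}
where
$$J(w)=\int_0^\infty\frac{e^{-2u}-g(u)e^{-wu}}{1-e^{-2u}}\,du .$$
By \eqref{g} and \eqref{off}, the second term on the right of \eqref{weil} is $O(d)$.

Let $w=\Theta+\mu_j$, so that $\Re w\ge-\frac12$. For $0\le u\le1/T$ the numerator in $J(w)$ is $\ll Tu+\min(1,|w|u)$, so this range contributes $O(\log(3+|\mu_j|))$. By \eqref{off}, the range $u>1/T$ contributes
$$-\tfrac12\log(1-e^{-2/T})+O(1)=\tfrac12\log T+O(1).$$
Thus the right side of \eqref{weil} is at most $\frac d2\log(N\log N)+O(\log \R)$. The lemma now follows from \eqref{g}.
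\end{proof}

A simple choice of $r_n$ already bounds the coefficients.

\begin{lemma}\label{one}
Let $L$ have abscissa $\Theta$. For every integer $\nu\ge1$ and every $N\ge3$,
\begin{equation}\label{oneeq}
\sum_{p^\nu\le N}\frac{|\Lambda_L(p^\nu)|^2}{p^{2\nu\Theta}}\le M(N)^2 ,
\end{equation}
where the sum is over primes $p$. Moreover $|\alpha_j(p)|\le p^\Theta$ for all $j$ and $p$.
\end{lemma}

\begin{proof}
Let $V$ be the sum in \eqref{oneeq}. In Lemma \ref{form} take $r_1=\sqrt V$, take $r_k=\Lambda_L(k)k^{-\Theta}$ when $k\le N$ is the $\nu$-th power of a prime, and take $r_k=0$ otherwise. Only $h=1$ contributes, so $2V^{3/2}\le2VM(N)$. This is \eqref{oneeq}.

Taking $N=p^\nu$ gives $\sum_j\alpha_j(p)^\nu\ll_{L}\nu p^{\nu\Theta}$. So the power series of $\sum_j(1-\alpha_j(p)X)^{-1}$ converges for $|X|<p^{-\Theta}$, which proves the last assertion.
\end{proof}

\subsection{Proof of the theorem}
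Let $\mathcal P$ be any set of primes. Put $r_n=b_n/\sqrt n$ if all the prime factors of $n$ lie in $\mathcal P$, and $r_n=0$ otherwise. Differentiating $L(s)^{1/d}$ gives
$$d\,b_n\log n=\sum_{kh=n}\Lambda_L(k)b_h .$$
Hence, with $\Theta=\frac12$, the left side in Lemma \ref{form} is exactly $2d\sum_{n\le N}|r_n|^2\log n$.

Write $\ell=(\log \R)/d>1$ and
$$B(u)=\sum_{n\le e^u}|r_n|^2,\qquad I(u)=\int_0^uB(v)\,dv=\sum_{n\le e^u}|r_n|^2(u-\log n).$$
Lemma \ref{form} with $N=e^u$ says that $2(uB(u)-I(u))\le(u+\log u+c_0\ell)B(u)$. Equivalently,
\begin{equation}\label{ode}
(u-\log u-c_0\ell)\,B(u)\le2I(u).
\end{equation}

Choose $c_1\ge2$ so large that $\log u+c_0\ell\le u/2$ for all $u\ge u_0:=c_1\ell=\log x_0$. For such $u$,
$$\frac{B(u)}{I(u)}\le\frac2u+\frac{4(\log u+c_0\ell)}{u^2}.$$
The left side is the derivative of $\log I(u)$, and the last term has bounded integral over $[u_0,\infty)$. Therefore
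$$I(u)\ll I(u_0)(u/u_0)^2\le B(u_0)u^2/u_0 .$$
Using \eqref{ode} once more, we obtain
\begin{equation}\label{growth}
B(u)\le\frac{4I(u)}u\ll B(u_0)\frac u{u_0}\qquad(u\ge u_0).
\end{equation}
When $\mathcal P$ is the set of all primes, this is \eqref{bn}.

Now let $\mathcal P$ be the set of primes exceeding $x_0$, so that $B(u)=1$ for $0\le u\le u_0$. Put $w_p=|a_p|^2/(d^2p)$ and $\delta=1/\log x$. By multiplicativity and \eqref{growth},
$$\prod_{x_0<p\le x}(1+w_pp^{-\delta})\le\sum_n\frac{|r_n|^2}{n^\delta}=\delta\int_0^\infty B(u)e^{-\delta u}du\ll\frac{\log x}{\log x_0}.$$
We have $1+w_p\le(1+w_pp^{-\delta})\exp(\delta w_p\log p)$. So \eqref{ap} will follow once we show that $\sum_{x_0<p\le x}w_p\log p\ll\log x$. By \eqref{oneeq} with $\nu=1$, we have $\sum_{p\le y}w_p\log^2p\ll\log^2y$ for $y\ge x_0$. Hence $\sum_{\sqrt y<p\le y}w_p\log p\ll\log y$. Summing this over those $y=x,x^{1/2},x^{1/4},\dots$ which are at least $x_0$ completes the proof. \qed

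\medskip
We shall apply the theorem in the following form.

\begin{lemma}\label{usable}
Let $L$ satisfy RH, and let $\mathcal E$ be the set of primes with $|a_p|>dp^{1/6}$. Then for $x\ge3$,
$$\sum_{\substack{p\le x\\ p\notin\mathcal E}}\frac{|a_p|^2}p\le d^2\log\log x+O_L(1).$$
Moreover
$$\sum_{p\in\mathcal E}\frac{|a_p|}p+\sum_{\nu\ge2}\sum_p\frac{|\Lambda_L(p^\nu)|}{p^\nu}<\infty .$$
\end{lemma}

\begin{proof}
For $p\notin\mathcal E$ we have $w_p\le p^{-2/3}$, so $w_p\le\log(1+w_p)+p^{-4/3}$. The first claim thus follows from \eqref{ap}.

For $p\in\mathcal E$ we have $|a_p|/p\le|a_p|^2p^{-7/6}$, which is summable by \eqref{oneeq}. Finally, there are $O(\sqrt N)$ higher prime powers $k$ in $(N,2N]$. By \eqref{oneeq} they satisfy $\sum|\Lambda_L(k)|^2/k\ll_L\log^3N$. Cauchy--Schwarz gives $\sum|\Lambda_L(k)|/k\ll_L N^{-1/4}\log^{3/2}N$, which is summable over dyadic $N$.
\end{proof}

\section{Upper and lower bounds at the edge}\label{edgesec}

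In this section implied constants may depend on $d$, and on $\Theta$ when $\Theta<1$. We write $Z=10\log \R$.

\subsection{A formula for $\log L(s)$}
Let $x\ge2$ and $y\ge ex$. Let $v(k)$ equal $1$ for $k\le x$, equal $\log(y/k)/\log(y/x)$ for $x<k\le y$, and vanish for $k>y$. Put
$$K(z)=\frac{y^z-x^z}{z^2\log(y/x)},\qquad\text{so that}\qquad |K(z)|\le\frac{2x^{\Re z}}{|z|^2\log(y/x)}\quad(\Re z\le0).$$
For $s=\sigma+it$ with $\sigma>1$ we have Selberg's explicit formula \cite{Sel}
\begin{equation}\label{sel}
-\frac{L'}L(s)=\sum_k\frac{\Lambda_L(k)v(k)}{k^s}+\sum_\rho K(\rho-s)-mK(1-s)+O(x^{1-\sigma}).
\end{equation}
It is obtained in the usual way, by moving the contour in $\frac1{2\pi i}\int-\frac{L'}L(s+z)K(z)\,dz$ from the far right to the far left. The error term stands for
$$\sum_{j}\sum_{l\ge0}K(-\mu_j-2l-s)-mK(-s),$$
and it is bounded using $\Re\mu_j\ge-1+\frac1{3d}$.

By Lemma \ref{one},
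\begin{equation}\label{point}
|\Lambda_L(k)|\le d\Lambda(k)k^\Theta ,
\end{equation}
where $\Lambda$ is the von Mangoldt function. In particular $\frac{L'}L(3+it)\ll1$. So \eqref{had} and Stirling's formula give
\begin{equation}\label{count}
\sum_\rho\frac1{1+(t-\Im\rho)^2}\ll\log\big(\R(1+|t|)\big).
\end{equation}

\begin{lemma}\label{short}
Let $L$ have abscissa $\Theta<1$. Let $x\ge3$ and $y=ex$, and put
$$S_x(t)=\Re\sum_{k\ge 2}\frac{\Lambda_L(k)v(k)}{k^{1+it}\log k},\qquad E_x(t)=1+\frac{x^{\Theta-1}\log(\R(1+|t|))}{\log x}.$$
Then
$$\log|L^*(1)|=S_x(0)-m\log\log x+O(E_x(0)),$$
and for $|t|\ge1$ we have $\log|L(1+it)|=S_x(t)+O(E_x(t))$.
\end{lemma}

\begin{proof}
By \eqref{count}, the sum over $\rho$ in \eqref{sel} is $\ll x^{\Theta-\sigma}\log(\R(1+|t|))$. Integrate \eqref{sel} over $\sigma>1+\delta$ and take real parts. If $|t|\ge1$, the term $-mK(1-s)$ contributes $O(1)$. If $t=0$ and $\delta<1/\log x$, it contributes
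$$m\int_\delta^\infty x^{-\xi}\frac{1-e^{-\xi}}{\xi^2}\,d\xi=-m\log(\delta\log x)+O(1).$$
Now let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For (b), take $x=Z$ in Lemma \ref{short}. By \eqref{point}, $S_x(0)\ll Z^\Theta/\log Z$. The other two terms obey the same bound.

For (c), take $x=\log^2|t|$, so that $E_x(t)\ll_L1$. By Lemma \ref{usable} and the inequality $|a_p|\le\frac d2+\frac{|a_p|^2}{2d}$,
$$|S_x(t)|\le\sum_{\substack{p\le ex\\ p\notin\mathcal E}}\frac{|a_p|}p+O_L(1)\le d\log\log x+O_L(1).$$
This gives both bounds in (c).

For (a), take $x=\sqrt Z$, $y=Z$ and $\sigma_0=1+2/\log x$. Let $F$ be the value of \eqref{had} at $\sigma_0$. Since $\Re\rho\le1$, we have $F\ge(\sigma_0-1)\sum_\rho|\sigma_0-\rho|^{-2}$. Hence $\sum_\rho|K(\rho-\sigma)|\le x^{1-\sigma}F$ for $\sigma\ge\sigma_0$. By \eqref{sel} and \eqref{point},
\begin{equation}\label{lp}
\Big|\frac{L'}L(\sigma)\Big|\le d\sum_{k\le Z}\frac{\Lambda(k)}{k^{\sigma-1}}+x^{1-\sigma}\big(F+O(\log x)\big)\qquad(\sigma\ge\sigma_0).
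\end{equation}
From the definition of $\Xi$ and from \eqref{lp},
$$F\le\Big|\frac{L'}L(\sigma_0)\Big|+O(Z)\le e^{-2}F+O(Z).$$
So $F\ll Z$. Integrating \eqref{lp} now gives $\log|L(\sigma_0)|\ll Z/\log Z$.

As in \cite{Li}, we pass to $s=1$ by using $|\Xi(1)|\le|\Xi(\sigma_0)|$, which follows from \eqref{had}. Between $1$ and $\sigma_0$, the logarithm of $|Q^{s/2}\prod_j\Gamma(\frac{s+\mu_j}2)|$ increases by at most $O((\sigma_0-1)\log \R)=O(Z/\log Z)$. This proves (a). \qed

\section{Rankin--Selberg $L$-functions and refined bounds}\label{rssec}

We use the following standard facts, for which see \cite[\S2 and Appendix]{ST}. Let $\pi$ be on $GL(n)$ and $\pi'$ on $GL(n')$.
\begin{itemize}
\item $L(s,\pi\times\tilde\pi')$ is an $L$-function of degree $nn'$ in our sense, and its Euler product converges absolutely for $\Re s>1$. Its parameters satisfy $\Re\mu_j\ge-1+\frac1{n^2+1}+\frac1{n'^2+1}$.
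\item The logarithm of its conductor is $\ll_{n,n'}\log(\R_\pi\R_{\pi'})$.
\item At $s=1$ it has a simple pole if $\pi\cong\pi'$. Otherwise it is holomorphic there, and non-zero by Shahidi \cite{Sh81}.
\item For all $k$ we have $\Lambda_{\pi\times\tilde\pi}(k)\ge0$ and
\begin{equation}\label{cs}
|\Lambda_{\pi\times\tilde\pi'}(k)|^2\le\Lambda_{\pi\times\tilde\pi}(k)\Lambda_{\pi'\times\tilde\pi'}(k).
\end{equation}
\end{itemize}

\begin{thm}\label{dom}
Let $L$ and $D$ be $L$-functions of conductor at most $\R$ which satisfy RH. Suppose that there are $l\ge1$ and $H>0$ such that, for all prime powers $k$,
$$\Lambda_D(k)\ge0,\qquad |\Lambda_L(k)|^l\le H\Lambda(k)^{l-1}\big(\Lambda(k)+\Lambda_D(k)\big).$$
Then
$$\log|L^*(1)|\ll\frac{(\log \R)^{1/(2l)}}{\log\log \R}.$$
The implied constant depends only on $l$, $H$ and the two degrees.
\end{thm}

The bound \eqref{quarter} is the case $L=L(s,\pi)$, $D=L(s,\pi\times\tilde\pi)$ and $l=2$. The hypothesis is then \eqref{cs} with $\pi'$ trivial.

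\subsection{Proof of Theorem \ref{dom}}
Let $Z=10\log \R$. Write down \eqref{sel} for $D$ with the two pairs of parameters $(x,ex)$ and $(ex,e^2x)$. Subtract, and let $s\to1$. The difference of the kernels is $x^z(e^z-1)^2/z^2$, and the difference of the weights is $\max(0,1-|\log(k/ex)|)$. By RH and \eqref{count},
$$\sum_k\frac{\Lambda_D(k)}k\max\big(0,1-|\log(k/ex)|\big)\ll1+\frac Z{\sqrt x}.$$
Since $\Lambda_D\ge0$, it follows that $\sum_{Y<k\le eY}\Lambda_D(k)/k\ll Z/\sqrt Y$ for $Z\le Y\le eZ^2$. In that range H\"older's inequality gives
$$\sum_{Y<k\le eY}\frac{|\Lambda_L(k)|}{k\log k}\ll\frac1{\log Z}\Big(\frac Z{\sqrt Y}\Big)^{1/l}.$$
Summing over $Y=Z,eZ,e^2Z,\dots$ shows that the range $Z<k\le eZ^2$ contributes $\ll Z^{1/(2l)}/\log Z$ to $\sum|\Lambda_L(k)|/(k\log k)$.

For $k\le Z$ we apply \eqref{point} to $D$. It gives $\Lambda_L(k)\ll\Lambda(k)k^{1/(2l)}$, so this range obeys the same bound. The theorem now follows from Lemma \ref{short} with $x=Z^2$. \qed

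\subsection{Proof of Corollary \ref{maass}}
The lifts $\sym^2f$ and $\sym^4f$ are cuspidal automorphic \cite{GJ}, \cite{Kim}, \cite{KS}. Take $L=L(s,\sym^2f)$ and $D=L(s,\sym^4f\times\sym^4f)$. Both have $\log \R\ll\log\lambda$.

Let $\alpha^{\pm1}$ be the Satake parameters of $f$ at $p$. For $k=p^\nu$ put $X=\alpha^\nu+\alpha^{-\nu}$, which is real. Then
$$\Lambda_L(k)=(X^2-1)\Lambda(k),\qquad\Lambda_D(k)=(X^4-3X^2+1)^2\Lambda(k).$$
Since $(X^2-1)^4\ll1+(X^4-3X^2+1)^2$, Theorem \ref{dom} applies with $l=4$. \qed

\subsection{Proof of Corollary \ref{smo}}
Let $\sigma\to1^+$. For a function $X$ on the primes write
$$\langle X\rangle=\Big(\log\frac1{\sigma-1}\Big)^{-1}\sideset{}{'}\sum_p\frac{X(p)}{p^\sigma}.$$
Here the sum omits the ramified primes and the set $\mathcal E$ of Lemma \ref{usable} for $L(s,\pi\times\tilde\pi)$. In part (a) it also omits that set for $L(s,\pi'\times\tilde\pi')$. By Lemma \ref{usable},
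\begin{equation}\label{four}
\langle|\lambda_\pi|^4\rangle\le n^4+o(1),
\end{equation}
and likewise for $\pi'$.

The omitted primes are negligible. To see this in (a), let $p$ be an omitted unramified prime. The larger of $|\lambda_\pi(p)|^2$ and $|\lambda_{\pi'}(p)|^2$ exceeds $n^2p^{1/6}$, so $p$ lies in the set $\mathcal E$ belonging to that representation. By Lemma \ref{usable}, the sum of $(1+|\lambda_\pi(p)|^2+|\lambda_{\pi'}(p)|^2)/p$ over the omitted primes therefore converges. In (b) the same holds without $\pi'$.

By Lemma \ref{usable} and \eqref{cs}, higher prime powers contribute $O(1)$ to the logarithms of all the $L$-functions concerned. Their behaviour at $s=1$ thus gives
$$\langle|\lambda_\pi|^2\rangle=1+o(1),\qquad\langle\Re\lambda_\pi\rangle=o(1),$$
and in part (a) also $\langle|\lambda_\pi-\lambda_{\pi'}|^2\rangle=2+o(1)$.

For (a), let $S$ be the set of primes with $\lambda_\pi(p)\ne\lambda_{\pi'}(p)$. By Cauchy--Schwarz, Minkowski's inequality and \eqref{four},
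$$4+o(1)\le\langle1_S\rangle\,\langle|\lambda_\pi-\lambda_{\pi'}|^4\rangle\le(16n^4+o(1))\langle1_S\rangle .$$

For (b), the numbers $\lambda_\pi(p)$ are real. H\"older's inequality gives $\langle\lambda_\pi^2\rangle^3\le\langle|\lambda_\pi|\rangle^2\langle\lambda_\pi^4\rangle$, so $\langle|\lambda_\pi|\rangle\ge n^{-2}+o(1)$. Let $S$ be the set of primes at which $\lambda_\pi(p)$ has a given sign. Since $\langle\lambda_\pi\rangle=o(1)$,
$$\frac1{2n^2}+o(1)\le\langle1_S|\lambda_\pi|\rangle\le\langle1_S\rangle^{1/2}\langle\lambda_\pi^2\rangle^{1/2}.$$
In both cases $\langle1_S\rangle\ge1/(4n^4)+o(1)$. \qed

\subsection{Proof of Corollary \ref{squares}}
We quote the following facts about the completed Langlands--Shahidi $L$-functions for $r=\sym^2$ and $r=\wedge^2$.
\begin{itemize}
\item They satisfy the usual functional equation \cite{Sh90}, and are bounded in vertical strips away from their poles \cite{GS}.
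\item They are holomorphic apart from at most simple poles at $0$ and $1$. This is due to Kim \cite{Kim99}, \cite{Kim00} when $\pi$ is not self-dual. When $\pi$ is self-dual it is due to Grbac \cite{Gr}, who uses Arthur's classification.
\item Their local $L$-factors and conductors are those given by the local Langlands correspondence \cite{He}. In particular, their product is the completed $L(s,\pi\times\pi)$.
\end{itemize}
For $d\ge n(n-1)/2$ we have $2/(n^2+1)\ge1/(3d)$. So both are $L$-functions in our sense, and the logarithms of their conductors are $\ll_n\log \R$. In $\Re s>1$ both are holomorphic and their product has no zeros. Hence both have abscissa $1$, and Theorem \ref{main}(a) applies. \qed

\section{Some remarks on sharpness}\label{remsec}

Lemma \ref{form} with $\Theta=\frac12$ can be viewed as an operator form of the Ramanujan conjecture. Indeed, suppose that $|\Lambda_L(k)|\le d\Lambda(k)$. Since $2|r_hr_{kh}|/\sqrt k\le|r_h|^2/k+|r_{kh}|^2$, the left side of the lemma is at most
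$$d\sum_{n\le N}|r_n|^2\Big(\sum_{k\le N/n}\frac{\Lambda(k)}k+\sum_{k\mid n}\Lambda(k)\Big)=d\big(\log N+O(1)\big)\sum_{n\le N}|r_n|^2 .$$
So RH and Ramanujan give the same leading term. For $L(s)=\zeta(s)^d$ we have $b_n=1$ and $a_p=d$. This shows that \eqref{bn} and \eqref{ap} are of the right order. By Littlewood's theorem that $\zeta(1+it)=\Omega(\log\log t)$, the exponent in the upper bound of Theorem \ref{main}(c) is also best possible.

No pointwise Ramanujan bound follows from RH in this generality. If $\chi$ is an odd primitive character, then $L(ds-\frac{d-1}2,\chi)$ is an $L$-function of degree $d$ in our sense. It satisfies RH exactly when $L(s,\chi)$ does, and yet $|\alpha_j(p)|=p^{1/2-1/(2d)}$ whenever $\chi(p)\ne0$.

In the conductor aspect, the losses in \eqref{edge} and \eqref{quarter} come from primes of size about $\log \R$. These are far smaller than the threshold $x_0$ in Theorem \ref{mean}. We do not know whether the exponents $\Theta$ and $\frac14$ can be lowered.

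\end{document}
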